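\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Assumption}[Theorem]{Assumption}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Dense Stokes Curves and the Failure of Borel Summability\\ for Third-Order Differential Equations\\ with a Large Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Stokes phenomena of the WKB solutions of $\psi'''=\eta^3P(x)\psi$ are located in a generic direction, for every polynomial $P$ with simple zeros: all new Stokes curves are effective, and no cancellation occurs. It is shown that these curves are dense in a region of the plane for the generic members of an open set of polynomials of any degree $d\geq 7$. In that region one of the WKB solutions has a Borel transform which extends to a half-strip at no point, and it is Borel summable only on a meagre set. Hence the decomposition into Stokes regions does not extend to higher-order equations. The construction also disproves a conjecture of Ionita and Morrissey on the generic local finiteness of spectral networks.

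\medskip
\noindent\emph{2020 Mathematics Subject Classification:} 34E20; 34M40; 34M60
\end{abstract}

\section{Introduction}

The Borel summability of WKB solutions is what allows the exact WKB analysis to speak about actual solutions. For a second-order equation with a polynomial potential the picture is complete. The Stokes curves form a finite graph and, in a generic direction, the WKB solutions are Borel summable in each component of its complement \cite{Ne1,Ni,V}. For higher-order equations, Berk, Nevins and Roberts \cite{BNR} found that a crossing of two Stokes curves may create a new one. Their rule grew into the theories of virtual turning points \cite{AKT,HKT} and of spectral networks \cite{GMN}. It is widely expected that the second-order picture survives once all new Stokes curves are drawn \cite{HN,I,KKRTT}, and applications depend on this. For instance, Aoki and Uchida \cite{AU} computed the Voros coefficients of the generalized hypergeometric equation together with their Borel sums. To deduce the parametric Stokes phenomena, they need regions in which the WKB solutions are Borel summable, and they leave this as a problem.

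The aim of this article is to show that the expectation is false in general. We study
\begin{gather}\label{eq}
\psi'''=\eta^3P(x)\psi,
\end{gather}
where $P$ is a non-constant polynomial with simple zeros. We first prove that, in a generic direction, the Borel transforms of the WKB solutions can all be continued along the ray of integration if and only if $x$ lies on no Stokes curve, ordinary or new (Theorem~\ref{thm1}). We then show that the Stokes curves can be dense in an open set, and that Borel summability fails at a generic point of this set in the sense of Baire (Theorem~\ref{thm2}). In particular, it fails at points which lie on no Stokes curve. This happens in every degree $d\geq7$, and it persists when $P$ is perturbed. For $P=1-x^d$ with $d$ large, it happens on most of the unit disc, for all three WKB solutions and in all but countably many directions. The density persists when the turning points split into simple ones, which disproves a conjecture of Ionita and Morrissey \cite{IM} (Corollary~\ref{cor}).

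Nemes \cite{Ne2} proved Borel summability in certain domains for a class of equations which contains \eqref{eq}, and Kidwai and Tahar \cite{KiT} studied the spectral networks of polynomial cubic differentials. Kuwagaki \cite{Ku} constructed Stokes graphs of higher order as unions of trees filtered by mass, and pointed out that the union might be dense. Dense spectra of BPS states were predicted on physical grounds in \cite{GLMMN}. Dense Stokes curves are also familiar for second-order equations with recurrent trajectories, for example on closed surfaces. In our examples no trajectory is recurrent, and the density comes from the creation of new Stokes curves alone. To our knowledge, neither this phenomenon nor its effect on Borel summability had been proved.

Our method has three ingredients. We concentrate the off-diagonal part of the equation near the Stokes curves by a gauge transformation which is smooth but not holomorphic. This is inspired by the treatment of scattering diagrams by Chan, Leung and Ma \cite{CLM}. We then determine the Stokes multipliers from the absence of monodromy, as in \cite{BNR,GMN,V}. The main difficulty is that contributions to a new Stokes curve may cancel, and we show that for \eqref{eq} they all have the same sign. Finally, we use seven ordinary Stokes curves as mirrors, which drive a new one around a hexagon. The return map is an irrational rotation.

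The article is organized as follows. In Section~\ref{s2}, we introduce the WKB solutions and the Stokes trees. In Section~\ref{s3}, we locate the singularities of the Borel transforms. In Section~\ref{s4}, we construct dense Stokes curves and prove the failure of Borel summability.

\section{WKB solutions and Stokes curves}\label{s2}

\subsection{The third-order equation with a large parameter}

The zeros of $P$ are called turning points, and $X$ denotes their complement in $\mathbb C$. We set $\omega=\ee^{2\pi\ii/3}$. Locally on $X$, we number the cube roots $\lambda_j$, $j\in\mathbb Z/3$, of $P$ so that $\lambda_{j+1}=\omega\lambda_j$. This numbering is unique up to a cyclic shift. All vectors and matrices below are indexed by the roots, so that they make sense globally on $X$.

We set $l=P'/(3P)$, $\sigma=l'-l^2/2$, $\varphi=\psi'+l\psi$ and
\begin{gather*}
Y_j=\tfrac13\big(\lambda_j\psi+\eta^{-1}\varphi+\eta^{-2}\lambda_j^{-1}\varphi'\big).
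\end{gather*}
Then $\psi=\sum_k\lambda_k^{-1}Y_k$ and $\varphi=\eta\sum_kY_k$. Equation \eqref{eq} is equivalent to
\begin{gather*}
Y_j'=\eta\lambda_jY_j+\frac{2\sigma\psi'+\sigma'\psi}{3\eta^2\lambda_j}.
\end{gather*}
Thus it takes the form
\begin{gather}\label{sys}
\dd Y=(\eta\Lambda+R)Y,\qquad \Lambda=\diag(\lambda_j\,\dd x),\qquad R=\eta^{-1}R_1+\eta^{-2}R_2,
\end{gather}
where $R_1$, $R_2$ are matrices of holomorphic $1$-forms on $X$. Comparing powers of $\eta$, we find a unique formal series $G=1+O\big(\eta^{-2}\big)$ with diagonal entries $1$ such that
\begin{gather}\label{formal}
\dd G=(\eta\Lambda+R)G-G(\eta\Lambda+A),\qquad A=\diag(RG).
\end{gather}
The $j$-th column of $G\exp\int(\eta\Lambda+A)$ corresponds to the WKB solution
\begin{gather*}
\psi_j=\exp\int S^{(j)}\,\dd x,\qquad S^{(j)}=\eta\lambda_j+O(1).
\end{gather*}

We use the local coordinate $w=\sqrt3\int\lambda_0\,\dd x$, and measure lengths by the flat metric $|\dd w|$. This metric is complete on $\mathbb C$ and has a cone point of angle $8\pi/3$ at each turning point. The forms $R_1$, $R_2$ are bounded for this metric outside any neighborhood of the turning points. For $i\neq j$, we define a unit vector $v_{ij}$ in the $w$-plane by
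\begin{gather*}
(\lambda_j-\lambda_i)\,\dd x=\overline{v_{ij}}\,\dd w .
\end{gather*}
We have $v_{ji}=-v_{ij}$ and $v_{ij}+v_{jk}=v_{ik}$. The vectors
\begin{gather}\label{order}
v_{10},\quad v_{12},\quad v_{02},\quad v_{01},\quad v_{21},\quad v_{20}
\end{gather}
have the arguments $\pi/6,3\pi/6,\dots,11\pi/6$. An oriented segment of direction $v_{ij}$ is said to be of type $(i,j)$.

\subsection{Borel transforms}

The Borel transform of $f=\sum_{n\geq0}f_n\eta^{-n}$ is $f_B(y)=\sum_{n\geq1}f_ny^{n-1}/(n-1)!$. We say that $f$ is Borel summable if $f_B$ converges, continues analytically along $[0,\infty)$, and satisfies $|f_B(y)|\leq K\ee^{Ky}$ there for some $K$. One often requires this on a half-strip $\{y\mid\dist(y,[0,\infty))<\delta\}$, which is a stronger condition. Borel summable series form an algebra, in which every $f$ with $f_0\neq0$ is invertible.

\begin{Definition}
The WKB solution $\psi_j$ is Borel summable at $x\in X$ if the $j$-th column $G^{(j)}$ of $G$ is Borel summable at $x$. Equivalently, $\eta^{-1}\psi_j'/\psi_j$ and $\eta^{-2}\psi_j''/\psi_j$ are Borel summable at $x$.
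\end{Definition}

This condition does not involve the normalization of $\psi_j$. It holds whenever $S^{(j)}-\eta\lambda_j$ and its derivative in $x$ are Borel summable.

We shall also use smooth functions of $x$ and $y\geq0$. They are multiplied by convolution in $y$, and a unit $1$ is adjoined. In this algebra $\eta^{-1}$ acts as $\int_0^y\dd y$, and $\eta$ acts as $\partial_y$ on functions which vanish at $y=0$. If $u$ is a matrix of smooth functions, then $1+u$ is invertible by the Neumann series.

Let $O\subset X$ be a flat disc of center $x_0$. The matrix $U=G\exp\int_{x_0}^xA$ satisfies
\begin{gather}\label{U}
\dd U=\eta[\Lambda,U]+RU,\qquad \diag U(x_0)=1.
\end{gather}

\begin{Lemma}\label{borel}\quad
\begin{itemize}\itemsep0pt
\item[\rm(i)] The series $G_B(x,y)$ converges for $|y|<\delta$, where $\delta>0$ is uniform outside any neighborhood of the turning points.
\item[\rm(ii)] Let $u$ be smooth on $O\times[0,E]$, and suppose that $1+u$ satisfies \eqref{U}. Then $u$ extends holomorphically to a neighborhood of $O\times[0,E]$.
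\item[\rm(iii)] Suppose that $G^{(j)}_B(x_0,y)$ extends holomorphically to $\dist(y,[0,E])<\delta$, where $\delta$ is less than the radius of $O$. Then $G^{(j)}_B(x,y)$ extends holomorphically to
\begin{gather*}
|w(x)-w(x_0)|+\dist(y,[0,E])<\delta .
\end{gather*}
\end{itemize}
\end{Lemma}

\begin{proof}
Write $U=1+u$, and let $u_1$, $u_2$ be the functions which represent $\eta^{-1}U$, $\eta^{-2}U$. Then $\partial_yu_1=u$, $\partial_yu_2=u_1$, and \eqref{U} gives
\begin{gather}\label{UB}
\dd u=[\Lambda,\partial_yu]+R_1u_1+R_2u_2 .
\end{gather}
In particular, $u$ is holomorphic in $x$. The off-diagonal part of \eqref{UB} can be solved for $\partial_yu_{ij}$. The diagonal part gives $\partial_yu_{jj}=\int_{x_0}^x(R_1u+R_2u_1)_{jj}$. Hence $\mathbf u=(u,u_1,u_2)$ satisfies $\partial_y\mathbf u=\mathcal D\mathbf u$, where $\mathcal D$ is a linear operator of order one in $x$, independent of $y$. For concentric discs $O'\Subset O''\Subset O$, Cauchy's estimate on $n$ intermediate discs gives
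\begin{gather*}
\sup_{O'}\big|\partial_y^n\mathbf u\big|=\sup_{O'}|\mathcal D^n\mathbf u|\leq C^nn!\sup_{O''}|\mathbf u| .
\end{gather*}
This proves (ii). The same estimate applies to the Taylor coefficients of the formal solution at $y=0$. Since $U(x_0)=G(x_0)$, it proves (i).

For (iii), we integrate the $j$-th column of \eqref{UB} along its characteristics. We obtain
\begin{gather*}
u_{ij}(x,y)=u_{ij}(x_0,y_{x_0})+\int_{x_0}^x(R_1u_1+R_2u_2)_{ij}(x',y_{x'}),\qquad y_{x'}=y+\int_{x'}^x(\lambda_i-\lambda_j)\,\dd x .
\end{gather*}
Since $|y_{x'}-y|\leq|w(x)-w(x')|$, the successive approximations for this linear system converge on the stated domain. That domain is convex in $y$, so we may divide by $U_{jj}$ there.
\end{proof}

\subsection{Stokes trees}

We describe the rule of \cite{BNR} by trees, following \cite{GMN,Ku}.

\begin{Definition}
A Stokes tree has a root in $X$, a type and a mass, and is defined recursively.
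\begin{itemize}\itemsep0pt
\item[(i)] A segment of type $(i,j)$ which starts at a turning point and otherwise lies in $X$ is a Stokes tree of type $(i,j)$. We call it a leaf.
\item[(ii)] Suppose that Stokes trees of types $(i,k)$ and $(k,j)$, $i\neq j$, have the same root. Adding a segment of type $(i,j)$ in $X$ which starts there, possibly of length zero, we get a Stokes tree of type $(i,j)$.
\end{itemize}
In both cases the root is the end of the last segment, and the mass is the total length of all segments. The roots of the trees of type $(i,j)$ trace out the Stokes curves of type $(i,j)$. Those given by (i) are called ordinary. We denote by $\W_E$ the union of the turning points and the roots of all trees of mass at most $E$.
\end{Definition}

Eight ordinary Stokes curves start at each turning point. From now on we impose the following condition.

\begin{Assumption}\label{asp}
No non-zero period of $\zeta\,\dd x$ on the curve $\zeta^3=P(x)$ is real.
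\end{Assumption}

\begin{Remark}
Borel summation in the direction $\theta$ amounts to replacing $P$ by $\ee^{-3\ii\theta}P$. For every $P$, Assumption~\ref{asp} then holds for all but countably many $\theta$.
\end{Remark}

\begin{Lemma}\label{generic}
Stokes trees with the same root and type have the same mass. No Stokes curve runs into a turning point. The directions of the trees with a given root lie among three cyclically consecutive members of \eqref{order}.
\end{Lemma}

\begin{proof}
By induction, the mass of a tree of type $(i,j)$ with root $x$ is the integral of $\zeta\,\dd x$ along a path from $(x,\lambda_i)$ to $(x,\lambda_j)$. Hence the difference of two such masses is a real period, and it vanishes. A tree running into a turning point would give a positive period. So would trees with a common root and with types $(i,j)$, $(j,i)$, or with types $(i,j)$, $(j,k)$, $(k,i)$. A set of directions which contains neither of these configurations lies among three consecutive ones.
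\end{proof}

We also need approximate trees. For small $\rho>0$, we surround each turning point by the closed octagon which consists of eight equilateral triangles of height $\rho$, with the ordinary Stokes curves as altitudes. Let $K_\rho$ be the union of these octagons. A $\rho$-tree is defined in the same way as a Stokes tree, except that its leaves start on $\partial K_\rho$ and that all its other points lie outside $K_\rho$.

\begin{Lemma}\label{finite}
Let $E>0$.
\begin{itemize}\itemsep0pt
\item[\rm(i)] Up to the length of the last segment, there are only finitely many Stokes trees of mass at most $E$. Thus $\W_E$ is a finite graph with straight edges.
\item[\rm(ii)] Let $\rho_n\to0$, and let $x_n$ be roots of $\rho_n$-trees of type $(i,j)$ and of mass at most $E$. If $x_n\to x\in X$, then $x$ is the root of a Stokes tree of type $(i,j)$ and of mass at most $E$.
\end{itemize}
\end{Lemma}

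\begin{proof}
We regard Stokes trees as $\rho$-trees with $\rho=0$. Choose $r_0$ such that the discs of radius $3r_0$ around the turning points are disjoint cones, and let $\rho\leq r_0$. We set $h=\dist(\cdot,K_\rho)$. Where $0<h<r_0$, this function is of class $C^1$, and it is piecewise the distance to a line or to a point. So it is convex along segments.

On a segment of direction $v$, we consider $g=\max(1-h/r_0,0)\,\partial_vh$. Its derivative along the segment is at least $-1/r_0$. It is additive at each junction, because $v_{ik}+v_{kj}=v_{ij}$. At the root we have $g\leq1$. At the start of a leaf we have $g\geq1/2$, because the sides of $K_\rho$ make angles of at least $\pi/6$ with the six directions. Hence a tree of mass at most $E$ has at most $2+2E/r_0$ leaves.

Two segments of finite length have finitely many transversal intersections. So (i) follows by induction on the number of leaves. For (ii), we pass to a subsequence of trees of one combinatorial type which converges uniformly. We follow the limit backwards from $x$, and cut each branch where it first meets a turning point. What remains is the required Stokes tree.
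\end{proof}

\section{Singularities of the Borel transforms}\label{s3}

\subsection{A smooth gauge transformation}

We fix $E>0$. Let $H=1+u$, where $u$ is a matrix of smooth functions of $(x,y)$ which vanishes at $y=0$. We define a matrix $B$ of $1$-forms in $x$, depending smoothly on $y$, by
\begin{gather}\label{gauge}
\dd H=(\eta\Lambda+R)H-H(\eta\Lambda+B).
\end{gather}
Here $\dd$ is the full exterior derivative, so that $B$ may contain $\dd\bar x$.

\begin{Lemma}\label{axial}
For every small $\rho>0$, there exist $\delta>0$ and such a matrix $H$ on $(X\setminus K_\rho)\times[0,\infty)$ with the following properties:
\begin{itemize}\itemsep0pt
\item[\rm(i)] For $y\leq\delta$, we have $H=1+G_B$, and $B$ is diagonal.
\item[\rm(ii)] For $y\leq E$ and $i\neq j$, we have $B_{ij}(v_{ij})=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Outside $K_{\rho/2}$, we multiply $G_B$ by a cut-off function of $y$, using Lemma~\ref{borel}(i). By \eqref{formal}, this gives (i), and it gives (ii) for $y\leq\delta$.

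Suppose that (ii) holds for $y\leq y_0$ outside $K_{\rho'}$, where $y_0\geq\delta$ and $\rho'<\rho$. Take $\rho'<\rho''<\rho$ and a smooth function $\chi$ which vanishes near $K_{\rho'}$ and equals $1$ outside $K_{\rho''}$. We solve
\begin{gather}\label{transport}
(\chi\partial_{v_{ij}}+\partial_y)h_{ij}=\chi\,(B+[B,h])_{ij}(v_{ij}),\qquad h|_{y=0}=0,
\end{gather}
for an off-diagonal matrix $h$. The vector field $\chi v_{ij}$ is smooth and complete on the six-fold cover of $X$ whose points are the pairs of a point and a type. Integration along its flow turns \eqref{transport} into a linear Volterra system in $y$, which contains no derivative of $h$. Hence there is a unique smooth solution. It vanishes for $y\leq y_0$, since $\chi B_{ij}(v_{ij})$ does.

We replace $H$ by $H(1+h)$. A convolution of two functions supported in $y\geq y_0$ is supported in $y\geq2y_0$. So, for $y\leq2y_0$, the form $B$ is replaced by
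\begin{gather*}
B+[B,h]+\eta[\Lambda,h]-\dd h .
\end{gather*}
We have $[\Lambda,h]_{ij}(v_{ij})=-h_{ij}$. Thus \eqref{transport} gives (ii) for $y\leq2y_0$ outside $K_{\rho''}$, and (i) is preserved. Finitely many such steps prove the lemma.
\end{proof}

\begin{Lemma}\label{support}
If $i\neq j$, $y\leq E$ and $B_{ij}(x,y)\neq0$, then $x$ is the root of a $\rho$-tree of type $(i,j)$ and of mass at most $y$.
\end{Lemma}

\begin{proof}
The connection $\dd-\eta\Lambda-R$ is flat, and hence so is $\dd-\eta\Lambda-B$. Let $k$ be the third index. Then
\begin{gather*}
\dd B_{ij}=\big(\eta(\lambda_i-\lambda_j)\,\dd x+B_{ii}-B_{jj}\big)\wedge B_{ij}+B_{ik}\wedge B_{kj}.
\end{gather*}
We contract this with $v=v_{ij}$ and use Lemma~\ref{axial}(ii). For $y\leq E$ we get
\begin{gather}\label{wave}
(\partial_v+\partial_y)B_{ij}=(B_{ii}-B_{jj})(v)\,B_{ij}+\iota_v(B_{ik}\wedge B_{kj}).
\end{gather}

We argue by induction on $\lceil y/\delta\rceil$. There is nothing to prove for $y\leq\delta$. If the segment $x-tv$, $0\leq t\leq y$, meets $K_\rho$, then it provides a tree with one leaf. Otherwise we regard \eqref{wave} as a linear Volterra equation for $B_{ij}$ on the triangle $\{(x-tv,y')\mid t,y'\geq0,\ t+y'\leq y\}$, with zero initial value. Its last term must be non-zero at some point $(x',y')$ of the triangle. So $B_{ik}(x',y_1)\neq0$ and $B_{kj}(x',y_2)\neq0$ for some $y_1$, $y_2$ with $y_1+y_2=y'$. Both numbers exceed $\delta$, and hence both are less than $y-\delta$. We join the two trees given by the induction hypothesis, and add the segment from $x'$ to $x$.
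\end{proof}

\begin{Lemma}\label{regular}
The series $G_B$ continues holomorphically to a neighborhood of $(\mathbb C\setminus\W_E)\times[0,E]$. Let $O\Subset\mathbb C\setminus\W_E$ be a flat disc. If $\rho$ is small, then the columns of $H$ are proportional to those of $1+G_B$ on $O\times[0,E]$, in the sense of convolution.
\end{Lemma}

\begin{proof}
By Lemmas~\ref{finite}(ii) and~\ref{support}, the form $B$ is diagonal on $O\times[0,E]$ for small $\rho$. It is then closed, by flatness. Let $x_0$ be the center of $O$. The matrix
\begin{gather*}
H\exp\left(\int_{x_0}^xB\right)(\diag H(x_0))^{-1}
\end{gather*}
satisfies \eqref{U} and equals $1+U_B$ for $y\leq\delta$. By Lemma~\ref{borel}(ii), it is the analytic continuation of $1+U_B$. Dividing each column by its diagonal entry, we get the lemma.
\end{proof}

\subsection{Stokes multipliers}

In this subsection $\eta$ is real and tends to $+\infty$. We fix $0<E'<E$, and write $\equiv$ for equality modulo $O\big(\ee^{-E'\eta}\big)$. We set $Lf=\int_0^E\ee^{-\eta y}f\,\dd y$ and let $L$ send the unit to $1$. Up to errors $O\big(\ee^{-E\eta}\big)$, the map $L$ is multiplicative and commutes with $\eta^{\pm1}$. Hence $LH$ and $LB$ satisfy \eqref{gauge} up to such an error, locally uniformly in $x$. We also have $LH=1+O\big(\eta^{-1}\big)$ and $LB=O\big(\eta^{-1}\big)$.

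Near a point $p$, we substitute $Y=(LH)\exp\big(\eta\int_p^x\Lambda\big)Z$ in \eqref{sys}. If we drop the error, we get
\begin{gather}\label{Z}
\dd Z=B^pZ,\qquad B^p_{ij}=\exp\left(\eta\int_p^x(\lambda_j-\lambda_i)\,\dd x\right)LB_{ij}.
\end{gather}
Consider a path of length at most $\varepsilon$ within distance $\varepsilon$ of $p$. The transport matrices of \eqref{sys} and \eqref{Z} along it are $O\big(\ee^{C\varepsilon\eta}\big)$, where $C$ is an absolute constant. By variation of constants, they correspond under the substitution up to $O\big(\ee^{-(E-C\varepsilon)\eta}\big)$. We fix $\varepsilon$ so small that these errors remain $O\big(\ee^{-E'\eta}\big)$ after multiplication by the boundedly many factors $\ee^{C\varepsilon\eta}$ which occur below.

The vertices of $\W_E$ are the turning points, the end points, and the points which carry more than one type. We cover $\W_E$ by finitely many non-overlapping polygons of perimeter and diameter less than $\varepsilon$. We require that each polygon meets $\W_E$ in a union of segments issuing from one interior point, its center, and contains no other vertex. We also require that its sides cross $\W_E$ transversally, away from the corners. Any point of $\W_E$ which is not a vertex can be made one of these crossing points.

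Around each crossing point $q$ we fix a short segment $\sigma_q$ of the side, oriented from the right of the Stokes curve to its left. We then take $\rho$ small. By Lemmas~\ref{finite}(ii) and~\ref{support}, $B$ is diagonal on the sides outside the segments $\sigma_q$. On $\sigma_q$, its only off-diagonal entry is $B_{ij}$, where $(i,j)$ is the type at $q$. We set
\begin{gather*}
F_{i,i+1}=E_{i,i+1},\qquad F_{i,i-1}=-E_{i,i-1},
\end{gather*}
where $E_{ij}$ denotes the matrix unit. The transport matrix of \eqref{Z} along $\sigma_q$, with $p=q$, has the form
\begin{gather}\label{mult}
D_q\big(1+n_q(\eta)\ee^{-m_q\eta}F_{ij}\big).
\end{gather}
Here $m_q$ is the mass at $q$, and $D_q=1+O\big(\eta^{-1}\big)$ is diagonal. This defines $n_q(\eta)$.

\begin{Lemma}\label{positive}
If $m_q<E'$, then $n_q(\eta)$ tends to the number $N_q\geq1$ of Stokes trees with root $q$ and type $(i,j)$.
\end{Lemma}

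\begin{proof}
We argue by induction on $m_q$. Consider the polygon which the Stokes curve leaves at $q$, and use \eqref{Z} with $p$ its center. This replaces the mass in \eqref{mult} by the mass of the same Stokes curve at $p$. We go around the polygon counterclockwise. In the resulting product we move all diagonal factors to the left, which multiplies each multiplier by $1+O\big(\eta^{-1}\big)$. We absorb these factors into the notation. We shall use the fact that the solutions of \eqref{eq} are entire.

Suppose first that $p$ is a turning point. Then the masses at $p$ vanish and $N_q=1$. As $\arg w$ runs from $0$ to $8\pi/3$, we cross eight curves. By \eqref{order}, their types are
\begin{gather*}
(1,0),\ (1,2),\ (0,2),\ (0,1),\ (2,1),\ (2,0),\ (1,0),\ (1,2).
\end{gather*}
Let $n_1,\dots,n_8$ be their multipliers, and set $T=Z_1-n_1Z_0+n_2Z_2$. The product of the eight unipotent factors sends $Z$ to $Z^*$, where
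\begin{gather*}
Z_0^*=Z_0-n_3Z_2+n_4T,\qquad Z_2^*=Z_2-n_5T+n_6Z_0^*,\qquad Z_1^*=T-n_7Z_0^*+n_8Z_2^* .
\end{gather*}
Along the loop, $\lambda_j$ is continued to $\lambda_{j+1}$. Hence these three linear forms tend to $Z_1$, $Z_0$ and $Z_2$, respectively. The first gives $n_4\to1$, $n_1\to1$ and $n_3-n_2n_4\to0$. The coefficients of $Z_0$ and $Z_1$ in the second give
\begin{gather*}
n_1n_5+o(1)n_6\to1,\qquad -n_5+(1+o(1))n_6\to0 .
\end{gather*}
So $n_5,n_6\to1$. The coefficient of $Z_2$ then gives $n_2\to1$, and hence $n_3\to1$. Finally, the third form gives $n_7,n_8\to1$.

Suppose next that $p\in X$. By Lemma~\ref{generic}, the types at $p$ lie among three types $\alpha$, $\gamma$, $\beta$ which are consecutive in the counterclockwise order. The signs in $F_{ij}$ have been chosen so that
\begin{gather}\label{bracket}
[F_\alpha,F_\beta]=F_\gamma,\qquad [F_\alpha,F_\gamma]=[F_\beta,F_\gamma]=0 .
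\end{gather}
Indeed, by cyclic symmetry it suffices to note that $[-E_{10},-E_{02}]=E_{12}$ and $[E_{12},E_{01}]=-E_{02}$.

Let $c_\alpha$, $c_\gamma$, $c_\beta$ be the coefficients $n\ee^{-m\eta}$ of the incoming curves, and $c'_\alpha$, $c'_\gamma$, $c'_\beta$ those of the outgoing curves. The coefficient of an absent curve is $0$. All factors are triangular for one ordering of the indices, so the collected diagonal factor is $\equiv1$. Therefore
\begin{gather*}
(1+c'_\beta F_\beta)(1+c'_\gamma F_\gamma)(1+c'_\alpha F_\alpha)\equiv(1+c_\alpha F_\alpha)(1+c_\gamma F_\gamma)(1+c_\beta F_\beta).
\end{gather*}
By \eqref{bracket}, this means that
\begin{gather*}
c'_\alpha\equiv c_\alpha,\qquad c'_\beta\equiv c_\beta,\qquad c'_\gamma\equiv c_\gamma+c_\alpha c_\beta .
\end{gather*}
If both $\alpha$ and $\beta$ are present, their masses at $p$ add up to that of $\gamma$, by Lemma~\ref{generic}. So all terms in the relation for $q$ carry the same exponential factor, and the induction hypothesis applies to its right-hand side. The numbers of trees satisfy the same relations $N'_\alpha=N_\alpha$, $N'_\beta=N_\beta$ and $N'_\gamma=N_\gamma+N_\alpha N_\beta$. This completes the induction.
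\end{proof}

\subsection{Effectiveness of all Stokes curves}

\begin{Theorem}\label{thm1}
Let $P$ be a non-constant polynomial with simple zeros which satisfies Assumption~{\rm\ref{asp}}, and let $x\in X$.
\begin{itemize}\itemsep0pt
\item[\rm(i)] If $x$ lies on no Stokes curve, then $G_B(x,y)$ continues analytically along $[0,\infty)$.
\item[\rm(ii)] Let $x$ be the root of a Stokes tree of type $(i,j)$ and of mass less than $E$. Then $G^{(j)}_B(x,y)$ cannot be continued along $[0,E]$. Moreover, $G_B^{(j)}$ is unbounded on $(O\setminus\W_E)\times[0,E]$ for every neighborhood $O$ of $x$.
\end{itemize}
\end{Theorem}

\begin{proof}
Part (i) follows from Lemma~\ref{regular}. By Lemma~\ref{borel}(iii), it suffices in (ii) to prove the unboundedness. Suppose that $G^{(j)}_B$ is bounded on $(O\setminus\W_E)\times[0,E]$.

We move slightly forward along the Stokes curve to a point $q\in O$ which is not a vertex and has mass $m<E$. We take $m<E'<E$ and make $q$ a crossing point, with $\sigma_q\subset O$. Let $q_-$ and $q_+$ be the initial and the final point of $\sigma_q$. On the two halves of $\sigma_q\setminus\{q\}$, we set
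\begin{gather*}
U_\pm=G^{(j)}\exp\int_{q_\pm}^xA_{jj}.
\end{gather*}
Since $A_{jj}=(RG)_{jj}$ involves only $G^{(j)}$, the Borel transforms of $U_\pm$ are bounded. Hence $LU_\pm$ satisfy the $j$-th column of the differential equation \eqref{U} with an error $O\big(\ee^{-E\eta}\big)$, uniformly up to $q$. Let $Y^\pm$ be the solution of \eqref{sys} which equals $\exp\big(\eta\int_q^x\lambda_j\,\dd x\big)LU_\pm$ at $q_\pm$. These two functions are then $\equiv$ on the whole half of $\sigma_q$. In particular, $Y^\pm(q)=e_j+o(1)$, where $e_j$ is the $j$-th unit vector.

Let $g_\pm\in L^\infty[0,E]$ be weak-$*$ limit points of $(G_{ij})_B(x,\cdot)$ as $x\to q$ on the two halves. Then
\begin{gather}\label{ratio}
Y^\pm_i(q)/Y^\pm_j(q)\equiv Lg_\pm .
\end{gather}

On the other hand, we may take $\rho$ so small that Lemma~\ref{regular} applies near $q_\pm$. Then $Y^\pm$ corresponds at $q_\pm$ to a vector $Z\equiv(1+o(1))e_j$, where the factor is a scalar. Let $\widetilde Y$ be the solution of \eqref{sys} which corresponds to $Z=e_i$ at $q_-$. System \eqref{Z} preserves the line of $e_i$ along $\sigma_q$, so $\widetilde Y(q)=e_i+o(1)$. By \eqref{mult} and Lemma~\ref{positive}, we have
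\begin{gather*}
Y^+(q)\equiv(1+o(1))\big(Y^-(q)+c\,\widetilde Y(q)\big),\qquad c=\pm(N_q+o(1))\ee^{-m\eta},
\end{gather*}
again with a scalar factor. Together with \eqref{ratio}, this gives
\begin{gather}\label{jump}
\int_0^E\ee^{\eta(m-y)}(g_+-g_-)(y)\,\dd y\longrightarrow\pm N_q\neq0 .
\end{gather}
The integral over $[m,E]$ tends to $0$, so the integral over $[0,m]$ is bounded. The theorem on bounded moments \cite{M} states that an integrable function $f$ vanishes almost everywhere if $\int_0^m\ee^{\eta t}f(t)\,\dd t$ is bounded as $\eta\to+\infty$. Hence $g_+=g_-$ on $[0,m]$. This contradicts \eqref{jump}.
\end{proof}

\section{Dense Stokes curves}\label{s4}

\subsection{A hexagon of mirrors}

Let $v_k=\ee^{k\pi\ii/3}v_0$, $k\in\mathbb Z/6$, be the six directions, starting from any one of them. We have $v_k+v_{k+2}=v_{k+1}$. We work in a flat disc whose center $o$ is the origin of $w$. The moment of a line of direction $v$ is the number $\im(\bar wv)$, which is constant on the line. Moments add when two Stokes curves create a new one.

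\begin{Lemma}\label{cage}
Let $\Delta\subset X$ be a flat disc of radius $24s$. Suppose that, for each $k\in\mathbb Z/6$, two full chords of $\Delta$ of direction $v_k$, possibly equal, lie on ordinary Stokes curves. Suppose that their moments $a_k$, $b_k$ satisfy
\begin{gather*}
0<a_k\leq s,\qquad |b_k|\leq s,\qquad \sum_kb_k<0 .
\end{gather*}
Then the Stokes curves of direction $v_0$ are dense in a neighborhood of the point $w=-8\ii sv_0$.
\end{Lemma}

\begin{proof}
We construct Stokes curves $C_n$, $n\geq0$, of direction $v_n$ and moment $\mu_n$. Let $C_0$ be the chord of moment $a_0$. The curve $C_{n+1}$ is created where $C_n$ crosses one of the two chords of direction $v_{n+2}$. We choose the chords in rounds of six steps. If a round starts with $\mu_n<8s$, we use the chords of moments $a_k$ throughout it. Otherwise we use those of moments $b_k$. Then all $\mu_n$ lie in $(0,20s]$, and $|\mu_{n+1}-\mu_n|\leq s$. During a round of the second kind, and one step before it, the moments are at least $2s$.

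We check that each crossing takes place. The line of $C_n$ is $w=(t-\ii\mu_n)v_n$, $t\in\mathbb R$. It meets the lines of $C_{n-1}$ and $C_{n+1}$ at
\begin{gather}\label{tpm}
t_-=-\frac{2\mu_{n-1}-\mu_n}{\sqrt3},\qquad t_+=\frac{2\mu_{n+1}-\mu_n}{\sqrt3},
\end{gather}
respectively. Thus $t_+-t_-=\frac2{\sqrt3}\big(\mu_{n-1}+(\mu_{n+1}-\mu_n)\big)$, which is positive in rounds of both kinds. At $t_+$ we have
\begin{gather*}
|w|^2=\tfrac43\big(\mu_n^2-\mu_n\mu_{n+1}+\mu_{n+1}^2\big)\leq\tfrac43(20s)^2<(24s)^2 .
\end{gather*}
So $C_n$ meets the required chord inside $\Delta$, after its own starting point.

We set $a=\sum a_k$ and $b=-\sum b_k$. Then $\mu_{6n+6}=\mu_{6n}+a$ if $\mu_{6n}<8s$, and $\mu_{6n+6}=\mu_{6n}-b$ otherwise. This sequence enters the interval $[8s-b,8s+a)$, on which the map is a rotation of a circle. If the rotation were periodic, we would find two Stokes trees with the same root and type, one of which properly contains the other. This contradicts Lemma~\ref{generic}. Hence the numbers $\mu_{6n}$ are dense in the interval. When $\mu_{6n}$ is close to $8s$, the curve $C_{6n}$ starts at $t_-<-3s$ and runs to the boundary of $\Delta$. The lemma follows.
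\end{proof}

\subsection{Failure of Borel summability}

\begin{Theorem}\label{thm2}
For every $d\geq7$, there is a non-empty open set of polynomials of degree $d$ with the following property. For each $P$ in this set which satisfies Assumption~{\rm\ref{asp}}, there are a non-empty simply connected open set $O\subset X$ and an index $j$ such that the following hold:
\begin{itemize}\itemsep0pt
\item[\rm(i)] The points $x$ for which $G^{(j)}_B(x,y)$ has a singularity on $[0,\infty)$ are dense in $O$.
\item[\rm(ii)] There is no $x\in O$ for which $G^{(j)}_B(x,y)$ extends holomorphically to a half-strip around $[0,\infty)$.
\item[\rm(iii)] The set of points of $O$ at which $\psi_j$ is Borel summable is meagre.
\end{itemize}
If $d>202$ and $P=c\big(1-x^d\big)$, $c\neq0$, satisfies Assumption~{\rm\ref{asp}}, then {\rm(i)--(iii)} hold for all three indices $j$ on
\begin{gather*}
O=\big\{|x|<1\ \big|\ |z(x)|<(1-202/d)\,z(1)\big\},\qquad z(x)=\int_0^x\big(1-t^d\big)^{1/3}\,\dd t .
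\end{gather*}
\end{Theorem}

\begin{proof}
We first show that (i)--(iii) hold whenever the Stokes curves of some type $(i,j)$ are dense in $O$. Part (i) is given by Theorem~\ref{thm1}(ii). If (ii) failed at $x_0$, then Lemma~\ref{borel}(iii) would give a continuation along $[0,\infty)$ for all $x$ near $x_0$, contrary to (i).

For (iii), let $O_K$ be the set of $x\in O$ for which $G_B^{(j)}$ continues along $[0,\infty)$ with the bound $K\ee^{Ky}$. Suppose that $O_K$ is dense in a non-empty open set $O'\subset O$. This set contains the root of a tree of type $(i,j)$, and we take $E$ greater than its mass. By Lemma~\ref{regular}, $G^{(j)}_B$ is continuous on $(O'\setminus\W_E)\times[0,E]$, and so it is bounded there by $K\ee^{KE}$. This contradicts Theorem~\ref{thm1}(ii). Hence each $O_K$, $K=1,2,\dots$, is nowhere dense, which proves (iii).

Next we construct the polynomials of degree $d\geq7$. We set $s=1/40$, $a_k=s/10$ for all $k$, $b_k=a_k$ for $k\neq0$, and $b_0=-9s/10$. The line of direction $v_k$ and moment $\mu$ enters the unit disc at $-\big(\sqrt{1-\mu^2}+\ii\mu\big)v_k$. Our seven lines thus give seven points of the unit circle, and we add $d-7$ other points of the circle. The convex hull of these $d$ points is a polygon which contains the closed disc of radius $24s$.

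To each side of the polygon we attach a perpendicular half-strip. At each vertex we insert an infinite sector between the two half-strips, so that the total angle becomes $8\pi/3$. We obtain a complete flat plane, on which $\dd w^3$ is a holomorphic cubic differential with $d$ simple zeros. Its end is bi-Lipschitz to the end of a cone, so the surface is conformally $\mathbb C$. We write $\dd w^3=3^{3/2}P(x)\,\dd x^3$. Then $P=Q\ee^{3h}$, with a polynomial $Q$ of degree $d$ and an entire function $h$. The metric $\big|x^d\ee^h\,\dd x\big|$ is complete at infinity. A holomorphic function without zeros near infinity which defines a complete metric there has at most a pole \cite[Lemma~9.6]{O}. So $h$ is constant, and $P$ is a polynomial of degree $d$.

The seven lines are ordinary Stokes curves of $P$, and they satisfy the hypotheses of Lemma~\ref{cage} with strict inequalities. The flat disc and the seven curves depend continuously on $P$. Hence the lemma applies to every nearby polynomial which satisfies Assumption~\ref{asp}.

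Finally, let $P=c\big(1-x^d\big)$, so that $w$ is a constant multiple of $z$. Since $\re z'>0$, the map $z$ is injective on the closed unit disc. The Taylor coefficients of $(1-u)^{1/3}$ after the first are negative, so $\re(1-u)^{1/3}\geq(1-|u|)^{1/3}$. For $|x|=1$, it follows that $|z(x)|\geq\re(z(x)/x)\geq z(1)$. Hence $X$ contains the flat disc $|z|<z(1)$, and the $d$ turning points are equally spaced on its boundary.

Let $r$ be the radius of this disc, and set $s=2\pi r/d$. In each of the six directions, the disc is crossed by ordinary Stokes curves which leave no gap wider than $s$. Take $p\in O$ and any direction $v_0$, and let $o$ be the point with $w(p)-w(o)=-8\ii sv_0$. Since $32s<202r/d$, the disc of radius $24s$ around $o$ lies in our flat disc. In each direction we can choose chords with moments $a_k\in(0,s]$ and $b_k\in[-s,0)$ about $o$. By Lemma~\ref{cage}, the Stokes curves of direction $v_0$ are dense near $p$. Thus the curves of all six types are dense in $O$.
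\end{proof}

\begin{Remark}
The union of all Stokes curves is a countable union of segments. So a generic point of $O$, in the sense of Baire, lies on no Stokes curve. At such a point the Borel transform continues along the whole ray by Theorem~\ref{thm1}(i), but it admits no exponential bound.
\end{Remark}

\subsection{Simple turning points}

Stokes trees are defined in the same way for a curve $\zeta^3+p(x)\zeta=q(x)$ with roots $\lambda_j$. Segments are replaced by trajectories on which $(\lambda_j-\lambda_i)\,\dd x$ is positive, and a leaf of type $(i,j)$ starts at a simple turning point where $\lambda_i=\lambda_j$. For a reduced divisor $D$ on $\mathbb P^1$, let $\mathcal B_D$ be the space of pairs $\big(p\,\dd x^2,q\,\dd x^3\big)$ with poles bounded by $2D$ and $3D$. It is the Hitchin base for ${\rm SL}_3$ with regular singular points. Ionita and Morrissey \cite[Section~4]{IM} conjectured that, on a dense open subset of the Hitchin base, the construction of the spectral network succeeds and its joints accumulate only at the singular points.

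\begin{Corollary}\label{cor}
There are a divisor $D$ and a non-empty open set $\Omega\subset\mathcal B_D$ with the following property. For a dense set of curves in $\Omega$, the Stokes curves generated by seven simple turning points are dense in an open set, and they have infinitely many joints in a compact subset of $\mathbb P^1\setminus D$. Hence the conjecture of Ionita and Morrissey is false.
\end{Corollary}

\begin{proof}
Let $P$ be the polynomial of degree $7$ constructed above. We first note that the proof of Lemma~\ref{cage} is stable under a small perturbation of the forms $\lambda_j\,\dd x$ on $\overline\Delta$ and of the seven chords. Indeed, the moment $-\im\int_o^x(\lambda_j-\lambda_i)\,\dd x$ is still constant on trajectories and exactly additive. The crossings are uniformly transversal and stay in a compact part of $\Delta$, and the lengths $t_+-t_-$ in \eqref{tpm} are bounded from below. So the conclusion holds for the perturbed curve if it has no non-zero real period. This last condition is dense in $\mathcal B_D$, as we see by rotating $\zeta$.

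It therefore suffices to find one curve in some $\mathcal B_D$ which is such a perturbation, and for which the seven chords come from simple turning points. These properties are open, so they define $\Omega$.

Let $D$ be the divisor of zeros of $f=1-(x/M)^7$, with $M$ large. We set
\begin{gather*}
q=P/f^3,\qquad p=\kappa^2Q/f^2,\qquad \deg Q\leq6 .
\end{gather*}
For $\kappa=0$, the seven chords start at the seven zeros of $P$, one at each. The values of $Q$ at these zeros can be prescribed freely. We show that, for a suitable value at a given zero, some Stokes curve from a simple turning point converges to the given chord as $\kappa\to+0$.

In a local coordinate $t$, we have $q\,\dd x^3=t\,\dd t^3$ and $p\,\dd x^2=-3\kappa^2h(t)\,\dd t^2$. We set $h_0=h(0)$ and rescale $t=\kappa^3\tau$. As $\kappa\to0$, the curve tends to $u^3-3h_0u=\tau$. Let $u_i$, $u_j$, $u_k$ be its roots, and let $\phi$ be the integral of $(u_j-u_i)\,\dd\tau$ from a turning point where $u_i=u_j$. Using $\int u\,\dd\tau=\frac34u^4-\frac32h_0u^2$, we find
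\begin{gather*}
\phi^2=\tfrac{27}{16}\,u_k^2\big(4h_0-u_k^2\big)^3 .
\end{gather*}
The only non-zero critical value of this polynomial in $u_k$ is a positive multiple of $h_0^4$. So, if $h_0^4\notin[0,\infty)$, an ordinary Stokes curve of the limit goes to infinity. It does so in the direction of one of the eight ordinary Stokes curves for $\kappa=0$. The symmetry $(u,h_0,\tau)\mapsto\big(\xi u,\xi^2h_0,\xi^3\tau\big)$, $\xi^8=1$, permutes these eight directions transitively. Hence we can choose $h_0$ so that the direction is that of the given chord.

For small $\kappa$, the actual Stokes curve follows this limit curve up to $|t|=K\kappa^3$, where $K$ is large and fixed. From there to a fixed distance, the integral of the difference of the two roots from the turning point is
\begin{gather*}
\tfrac34\big(\omega^j-\omega^i\big)t^{4/3}\big(1+O\big(\kappa^2|t|^{-2/3}\big)\big).
\end{gather*}
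So the curve stays within an angle $O\big(\kappa^2|t|^{-2/3}\big)$ of the given direction, and it converges to the chord.
\end{proof}

\section{Concluding remarks and future problems}

We have shown that every Stokes curve of \eqref{eq} is effective (Theorem~\ref{thm1}), and that there may be an open set which meets no Stokes region (Theorem~\ref{thm2}). A general summability theorem for higher-order equations must therefore have a different form from the second-order one. Our results do not exclude summability at Lebesgue almost every point. Nor do they exclude summability off the Stokes curves in a weaker sense, in which the exponential bound is required only of a primitive of the Borel transform.

Three questions are not settled here. First, we have not determined whether dense Stokes curves occur for $\deg P\leq6$. Second, Corollary~\ref{cor} concerns the Stokes geometry only. Near a simple turning point the cyclic order \eqref{order} changes, so the sign in \eqref{bracket} is not constant, and cancellations have to be controlled in another way. Third, our examples do not include the generalized hypergeometric equation of \cite{AU}. It would be interesting to know for which of its parameters the mechanism of Lemma~\ref{cage} is present.

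\end{document}
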